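\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\F{\mathbb F}
\def\OO{\mathcal O}\def\BB{\mathcal B}\def\WW{\mathcal W}
\def\HH{\mathbf H}\def\zz{\mathbf z}\def\xx{\mathbf x}
\DeclareMathOperator{\spc}{sp}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Twisted central periods in all weights]
{Twisted central periods of cusp forms of all weights\\ and symbols of Jacobi theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at least one quarter of all fundamental discriminants $D$ have the following property: for every Hecke cusp form $f$ on $SL_2(\Z)$, of any weight $k$, the central value $L(f,\chi_D,k/2)$ is non-zero unless the functional equation forces it to vanish. We also obtain non-vanishing in all weights of one class modulo~4 for infinitely many non-real characters. The proof replaces the product of two theta quotients, which generates the period polynomials, by a Steinberg symbol.
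\end{abstract}

\maketitle

\section{Introduction and statement of theorems}

Let $\BB_k$ be the basis of normalized Hecke eigenforms of $S_k(SL_2(\Z))$. The coefficients of the period polynomial of $f\in\BB_k$ are elementary multiples of $L(f,1),\dots,L(f,k-1)$. Zagier~\cite{Z} found that the period polynomials of the Hecke forms of all weights are generated by one product of Jacobi theta quotients, and Choie, Park and Zagier~\cite{CPZ} extended this to squarefree level. Such a formula computes the periods in any given weight, but it does not tell us whether they can be zero. Since $k$ is even, the Euler product and the functional equation settle this question except at the centre.

The same question arises for each twist $L(f,\chi,s)=\sum\chi(n)a_n(f)n^{-s}$. If $\chi=\chi_D$ is the quadratic character of a fundamental discriminant $D$, the sign of the functional equation is that of $(-1)^{k/2}D$, and one expects (see \cite[\S7]{KLNNX}) that
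\begin{equation}\label{conj}
L(f,\chi_D,k/2)\ne0\qquad\text{for all $k$ with $(-1)^{k/2}D>0$ and all $f\in\BB_k$.}
\end{equation}
By the formula of Kohnen and Zagier~\cite{KZ}, this says that the $|D|$-th Fourier coefficient of a cuspidal eigenform in the plus space of weight $(k+1)/2$ is never zero. Equivalently, the $D$-th Shimura map from this space to $S_k(SL_2(\Z))$ is an isomorphism for each of these weights.

Jin~\cite{Ji} recently proved \eqref{conj} for $D=1$, where it was conjectured by Zagier, and for $D=5,13,29,-3,-11,-19$. Xue~\cite{Xu} proved it for explicit families of discriminants, and showed for each fixed $D$ that the proportion of exceptional $f$ tends to~0 as $k$ grows. Both authors work modulo~2. Jin's congruence applies to an odd $D$ whenever the $|D|$-th coefficient of $\Delta$, $\Delta^3$, $\Delta^5$ or $\Delta^7$ is odd, and by a theorem of Serre~\cite{Se} a condition of this kind holds only on a set of density zero. In the other direction, Kohnen~\cite{Ko} used congruences modulo~3 to show that in each weight $k\ge12$ divisible by~4 \emph{some} $f\in\BB_k$ has a positive proportion of non-vanishing twists. (The idea of combining such congruences with the Davenport--Heilbronn theorem also appears in the work of James~\cite{Ja} and Vatsal~\cite{Va}.) To our knowledge, \eqref{conj} was not known for any set of $D$ of positive density.

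For $D\ne1,-3$, let $D^+>0$ and $D^-<0$ be the discriminants of the two fields $\Q(\sqrt D)$ and $\Q(\sqrt{-3D})$, and let $h(D^\pm)$ be their class numbers. We call $D$ \emph{regular} if
\begin{equation}\label{reg}
D\equiv2\!\!\pmod3\quad\text{or}\quad D\equiv3\!\!\pmod9,\qquad\text{and}\qquad3\nmid h(D^-).
\end{equation}

\begin{theorem}\label{T1}
Let $D$ be a regular discriminant. Then $L(f,\chi_D,k/2)>0$ for every $k$ with $(-1)^{k/2}D>0$ and every $f\in\BB_k$. The regular discriminants have lower density at least $1/4$ among the fundamental discriminants of either sign.
\end{theorem}

Our proof of non-vanishing does not use forms of half-integral weight, and so it extends to $L$-functions that are not self-dual.

\begin{theorem}\label{T2}
Let $D$ be regular, and let $\psi$ be a primitive Dirichlet character of $3$-power order such that $\psi(3)=1$ and $\chi_D(\ell)=-1$ for every prime $\ell$ dividing its conductor. Then $L(f,\chi_D\psi,k/2)\ne0$ for every $k$ with $(-1)^{k/2}D>0$ and every $f\in\BB_k$.
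\end{theorem}

We do not prove \eqref{conj} for all $D$: both conditions in \eqref{reg} are essential to the argument.

The idea is as follows. The Eisenstein series whose products appear in \cite{Z,CPZ} come from logarithmic derivatives of the Jacobi theta function. We take instead two values of that function at torsion points and form their Steinberg symbol. These are the elements of Beilinson and Kato~\cite{Ka}, and Goncharov~\cite{Go} and Brunault~\cite{Br} showed that they satisfy the same relations as periods. Like the theta product, they see all weights at once. They also have an integral structure, and the modular curves of level $3^n$ form a pro-3 tower over a curve of genus zero. By Nakayama's lemma, a statement about all weights therefore reduces to one computation modulo~3 at a cusp. Beilinson elements were evaluated at cusps, for a different purpose, by Fukaya and Kato~\cite{FK}.

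In Section~2 we fix notation and compute the Galois cohomology that we need. Section~3 contains the computation at the cusp. In Section~4 we deduce that Kato's zeta element generates the Iwasawa cohomology of each of our twists. Section~5 combines this with the functional equation of the 3-adic $L$-functions to prove Theorem~\ref{T1}. There we also determine the Selmer group and the 3-adic order of vanishing for both signs (Theorem~\ref{T3}). Examples are given in Section~6, and Theorem~\ref{T2} is proved in the last section.

\section{Hecke forms of level one and Galois cohomology modulo 3}

We fix $D$ and $\psi$ as in Theorem~\ref{T2}; for Theorem~\ref{T1} take $\psi=1$. Let $d$ be the one of $D^+,D^-$ which is $\equiv2\pmod3$, so that $D=d$ or $D=-3d$. Put
$$\chi=\chi_d,\qquad\omega=\chi_{-3},\qquad\xi=\chi\psi,\qquad R=\Z[1/3M],\qquad A=R[\mu_3],$$
where $M$ is the conductor of $\xi$, which is prime to~3. Dirichlet characters are viewed as Galois characters through the action on roots of unity. Cohomology of rings and schemes is \'etale cohomology. We let $E$ be a finite extension of $\Q_3$, enlarged when necessary, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$, and we fix an isomorphism $\overline\Q_3\cong\C$.

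Let $K=\Q(\sqrt d,\sqrt{-3})$. By Scholz's reflection theorem \cite[Theorem 10.10]{Wa}, $3\nmid h(D^-)$ implies $3\nmid h(D^+)$. The odd part of the class group of $K$ is the sum of those of its quadratic subfields, so $K$ has class number prime to~3. Moreover,
\begin{equation}\label{nosplit}
\text{no prime of $\Q(\mu_3)$ dividing $3M$ splits in $K$.}
\end{equation}
Indeed, the prime above 3 is inert because $\chi(3)=-1$, and the primes dividing $d$ ramify. A prime $\ell$ dividing the conductor of $\psi$ is $\equiv1\pmod3$ and has $\chi(\ell)=\chi_D(\ell)=-1$, so the primes above it are inert.

\begin{lemma}\label{L1}
The group $H^i(A,\F_3(\chi))$ has dimension $1$ for $i=1$ and is zero for all other~$i$.
\end{lemma}

\begin{proof}
Let $B=\OO_K[1/3M]$. Since $\mu_3\subset A$, the group in question is isomorphic to the $(-1)$-eigenspace of $\Gal(K/\Q(\mu_3))$ on $H^i(B,\mu_3)$. This vanishes for $i=0$ and for $i\ge3$. As $\operatorname{Pic}B$ has order prime to~3, Kummer theory identifies $H^1(B,\mu_3)$ with $B^\times/B^{\times3}$ and embeds $H^2(B,\mu_3)$, through the Brauer group, in $\bigoplus_{v\mid3M}\Z/3$. By \eqref{nosplit} the involution fixes each of these primes $v$. Hence the eigenspace is zero for $i=2$, and for $i=1$ it is that of $\OO_K^\times/\OO_K^{\times3}$, which is spanned by the fundamental unit of $\Q(\sqrt{D^+})$.
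\end{proof}

\begin{lemma}\label{L2}
Let $T$ be a representation of $\Gal(\overline\Q/\Q)$ on a free $\OO$-module of rank $2$, unramified outside $3M$, such that $\overline T=T/\varpi T$ has constituents $\chi$ and $\chi\omega$. Then:
\begin{itemize}
\item[(i)] $H^1(R,T)$ and $H^1(\Q_3,T)$ are free of ranks $1$ and $2$, with reductions $H^1(R,\overline T)$ and $H^1(\Q_3,\overline T)$;
\item[(ii)] $H^1(\Q_\ell,T)=0$ for $\ell\mid M$;
\item[(iii)] the map $H^1(R,\overline T)\to H^1(\Q_3,\overline T)$ is injective.
\end{itemize}
In particular $H^1(R,T)$ injects into $H^1(\Q_3,T)$ as a direct summand.
\end{lemma}

\begin{proof}
We have $H^i(A,\F(\chi))=H^i(R,\F(\chi))\oplus H^i(R,\F(\chi\omega))$. So by Lemma~\ref{L1}, $H^i(R,\overline T)$ has dimension 1 for $i=1$ and vanishes otherwise. By \eqref{nosplit}, both $\chi$ and $\chi\omega$ are locally non-trivial at every $\ell\mid3M$. The Cartier dual $\overline T^*(1)$ has the same constituents as $\overline T$, so $H^0(\Q_\ell,\overline T)=H^2(\Q_\ell,\overline T)=0$. By the local Euler characteristic formula, $H^1(\Q_\ell,\overline T)$ is zero for $\ell\mid M$ and has dimension 2 for $\ell=3$. The long exact sequences for multiplication by $\varpi$ now give (i) and (ii). Finally, by Poitou--Tate duality the kernel in (iii) is dual to a subgroup of $H^2(R,\overline T^*(1))=0$.
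\end{proof}

Now let $f=\sum a_nq^n\in\BB_k$. Let $V_f$ be Deligne's representation over $E$, normalized as in \cite{Ka} so that a geometric Frobenius element at $\ell\ne3$ has trace $a_\ell$ and $\det V_f=E(1-k)$. It is crystalline at~3. We use the congruences of Hatada~\cite{Ha}, which hold in all weights:
\begin{equation}\label{hat}
a_\ell\equiv1+\ell\ \ (\ell\ne3)\quad\text{and}\quad a_3\equiv0\pmod\varpi,\qquad a_3\equiv4\pmod 8.
\end{equation}
The last one is a congruence of algebraic integers. Put
$$V=V_f(k-1)\otimes\xi .$$
We identify $\Gal(\Q(\mu_{3^\infty})/\Q)$ with $\Z_3^\times$. A continuous character $\kappa:\Z_3^\times\to\OO^\times$ reduces to $1$ or $\omega$, and by \eqref{hat} the reduction of $V_f$ has constituents $1$ and $\omega$. Hence Lemma~\ref{L2} applies to every stable lattice in $V\otimes\kappa^{-1}$.

\section{Symbols of theta functions and their values at a cusp}

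For an integer $L\ge3$ invertible in $R$, let $Y(L)$ be the moduli scheme over $R$ of elliptic curves with a basis $(e_1,e_2)$ of their $L$-torsion. Write $Y_n=Y(3^n)$ for $n\ge1$. The Hesse pencil identifies $Y_1$ with the complement of the four disjoint sections $\{\infty\}\cup\mu_3$ in $\mathbb P^1_A$. The group $SL_2(\F_3)$ acts on $Y_1$ over $A$ and permutes these four cusps through the alternating group.

\begin{lemma}\label{L3}
$H^2(Y_1,\F(2)\otimes\chi)$ is an irreducible representation of $SL_2(\F_3)$ of dimension~$3$.
\end{lemma}

\begin{proof}
Tate twists of $\F$ are trivial over $A$, so we take coefficients $\F(\chi)$ throughout. We have $H^i(\mathbb P^1_A)=H^i(A)\oplus H^{i-2}(A)$. By Lemma~\ref{L1}, the Gysin sequence becomes
$$0\longrightarrow H^2(Y_1)\longrightarrow H^1(A)^4\xrightarrow{\ \rm sum\ }H^1(A),\qquad H^1(A)\cong\F.$$
Thus $H^2(Y_1)$ is the space of vectors in $\F^4$ with sum zero. Under the Klein four-group it is the sum of the three non-trivial characters, and these are permuted transitively.
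\end{proof}

Choose an integer $c$ prime to $6M$ with $c\equiv1\pmod3$ and $\chi(c)=-1$. With $q=e^{2\pi i\tau}$, let
$$\theta_\tau(t)=q^{1/8}\,(e^{t/2}-e^{-t/2})\prod_{n\ge1}(1-q^n)(1-q^ne^t)(1-q^ne^{-t})$$
be the Jacobi theta function. The quotient $\eta(\tau)^{1-c^2}\theta_\tau(t)^{c^2}/\theta_\tau(ct)$ is an elliptic function of $t$. For $(a,b)\in(\Z/L)^2$ of order $L$, its value at $t=2\pi i(a\tau+b)/L$ is, up to sign, the Siegel unit ${}_cg_{a/L,b/L}$ of \cite[\S1]{Ka}, a unit on $Y(L)$. We denote this unit by $g_{a,b}$. The group $GL_2(\Z/L)$ permutes these units through its action on the row vector $(a,b)$. The product expansion shows that the order of $g_{a,b}$ in $q^{1/L}$ is
$$o(a)=\frac L2\Bigl(c^2B_2\bigl(\{a/L\}\bigr)-B_2\bigl(\{ca/L\}\bigr)\Bigr),$$
where $B_2$ is the Bernoulli polynomial. It also shows that, up to a root of unity, the leading coefficient is $1$ if $a\ne0$ and $(1-\zeta^b)^{c^2}/(1-\zeta^{cb})$ if $a=0$, where $\zeta=e^{2\pi i/L}$.

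For $L=3^nM$ let
$$s_n=\{g_{1,0},\,g_{0,1}\}\in H^2(Y(3^nM),\Z_3(2))$$
be the cup product of the two Kummer classes. The $s_n$, $n\ge1$, are compatible under traces. This is \cite[Proposition 2.3]{Ka}; its proof uses only the projection formula and norm relations between units, and so is valid over~$R$. The Weil pairing provides a primitive $M$-th root of unity on $Y(3^nM)$, and hence a trivialization of the sheaf $\OO(\xi)$, compatibly in $n$. Taking the trace of $s_n$ down to $Y_n$ we therefore obtain trace-compatible classes
$$z_n\in H^2(Y_n,\OO(2)\otimes\xi)\qquad(n\ge1).$$

\begin{proposition}\label{P1}
The reduction $\bar z_1\in H^2(Y_1,\F(2)\otimes\chi)$ is not zero.
\end{proposition}

\begin{proof}
Let $L=3M$. Since $\xi\equiv\chi\pmod\varpi$, the pull-back of $\bar z_1$ to $Y(L)$ is the class of
$$s=\sum\chi(ab'-a'b)\,\{g_{a,b},\,g_{a',b'}\},$$
the sum being over all $\left(\begin{smallmatrix}a&b\\a'&b'\end{smallmatrix}\right)\in GL_2(\Z/L)$ congruent to the identity modulo~3. We restrict further to the field $\Q(\zeta)((q^{1/L}))$ and take the residue, which on symbols is the tame symbol $\partial$ up to sign. Let $U$ be the quotient of $\Q(\zeta)^\times$ by its roots of unity. It is torsion-free; we write it additively, with $[x]$ the class of $x$. It suffices to show that $\partial s\notin3U$.

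In each term $a\ne0$, so the leading coefficient of $g_{a,b}$ is trivial in $U$, and only the terms with $a'=0$ contribute. In these terms $b$ takes $M$ values, while $a$ and $b'$ run over the group $H=\{a\in(\Z/L)^\times:a\equiv1\bmod3\}$. Since $c\in H$ and $\chi(c)=-1$, we find in $U\otimes\Q$
$$\partial s=\pm M(c^2+1)^2\cdot\frac L2\sum_{a\in H}\chi(a)B_2(\{a/L\})\cdot\sum_{b'\in H}\chi(b')\,[1-\zeta^{b'}].$$
The even character $\chi_+=\chi_{D^+}$ agrees with $\chi$ on $H$, and $(\Z/L)^\times=H\times\{\pm1\}$. So each sum is half the sum over $(\Z/L)^\times$ with $\chi_+$ in place of $\chi$. The first then gives a generalized Bernoulli number. The second is given by Dirichlet's class number formula, according to which $\prod_{b\bmod D^+}(1-e^{2\pi ib/D^+})^{\chi_+(b)}=u^{-2h(D^+)}$, where $u>1$ is the fundamental unit of $\Q(\sqrt{D^+})$. Inserting the Euler factors at the primes dividing $L$, we get
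\begin{equation}\label{tame}
\partial s=\pm\frac{M(c^2+1)^2}4\prod_{\ell\mid L}\bigl(1-\ell\chi_+(\ell)\bigr)\bigl(1-\chi_+(\ell)\bigr)\cdot B_{2,\chi_+}\,h(D^+)\,[u].
\end{equation}

We claim that the rational number multiplying $[u]$ is a 3-adic unit. The integers $M$, $c^2+1$ and $h(D^+)$ are prime to 3. For $\ell\mid L$ we have $\chi_+(\ell)\in\{0,-1\}$, and the value $-1$ occurs only if $\ell=3$ or $\ell\equiv1\pmod 3$; so the Euler factors are prime to~3. The Kubota--Leopoldt function satisfies $L_3(-1,\chi_+)\equiv L_3(0,\chi_+)\pmod3$, because $\chi_+\ne1$ and $9\nmid D^+$ \cite[Theorem 5.11 and Corollary 5.13]{Wa}. This congruence reads
$$-\tfrac12\bigl(1-3\chi_+(3)\bigr)B_{2,\chi_+}\equiv\bigl(1-\chi_{D^-}(3)\bigr)\,\frac{2h(D^-)}{w}\pmod3,$$
where $w\in\{2,4\}$ is the number of roots of unity in $\Q(\sqrt{D^-})$. The right side is a unit by \eqref{reg}, which proves the claim.

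Finally, $[u]\notin3U$. Otherwise $u$ would be $x^3$ times a root of unity, so that $u^2=(x\bar x)^3$, and the real cube root of $u$ would lie in an abelian field. The real field that it generates over $\Q(\sqrt{D^+})$ would then be Galois. This is impossible, since $X^3-u$ is irreducible over $\Q(\sqrt{D^+})$ and has non-real roots.
\end{proof}

\section{Symbols and cusp forms of all weights}

The Galois group of the tower $(Y_n)$ over $Y_1$ is the pro-3 group
$$G=\ker\bigl(GL_2(\Z_3)\to GL_2(\F_3)\bigr).$$
Let $W$ be a finitely generated $\OO$-module with a continuous action of $G$, and let $\WW$ be the corresponding sheaf on $Y_1$. If $W$ is finite, each $w\in W$ is a section of $\WW$ over $Y_n$ for large $n$. For $\gamma\in SL_2(\Z)$ we then put
$$m_\gamma(w)=\tr_{Y_n/Y_1}(\gamma^*z_n\cup w)\in H^2(Y_1,\WW(2)\otimes\xi).$$
This is independent of $n$ by the projection formula, and it is functorial in $W$. For general $W$ we define $m_\gamma$ by passing to the limit.

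\begin{proposition}\label{P2}
For every $W$ the classes $m_\gamma(w)$ generate $H^2(Y_1,\WW(2)\otimes\xi)$.
\end{proposition}

\begin{proof}
Denote this group by $H(W)$. Let $\gamma_1,\dots,\gamma_{24}$ represent $SL_2(\F_3)$, and consider $m=\sum m_{\gamma_i}:W^{24}\to H(W)$. For $W=\F$ its image is spanned by the $\gamma_i^*\bar z_1$, so $m$ is onto by Lemma~\ref{L3} and Proposition~\ref{P1}.

Suppose that $0\to W'\to W\to W''\to0$ is exact and that $m$ is onto for $W'$ and $W''$. Given $x\in H(W)$, we can subtract an element of $m(W^{24})$ so that $x$ maps to zero in $H(W'')$. It then comes from $H(W')=m(W'^{\,24})$. So $m$ is onto for $W$.

Since $G$ is pro-3, every finite $W$ is a successive extension of copies of $\F$, and the result follows for finite $W$. The general case follows because an inverse limit of surjections of finite groups is surjective.
\end{proof}

Let $f\in\BB_k$ and $V$ be as in Section~2. Put $\Lambda=\OO[[\Z_3^\times]]\otimes\Q$ and
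$$\HH=\Bigl(\varprojlim_nH^1(R[\mu_{3^n}],T)\Bigr)\otimes\Q,$$
where $T$ is a stable lattice in $V$. For each character $\kappa$ of $\Z_3^\times$ there is a specialization map $\spc_\kappa:\HH\to H^1(R,V\otimes\kappa^{-1})$, and $\spc_\kappa(\lambda x)=\kappa(\lambda)\spc_\kappa(x)$ for $\lambda\in\Lambda$.

We apply Proposition~\ref{P2} to
$$\WW=\Sym^{k-2}(\mathcal T)(-1)\otimes\kappa^{-1},$$
where $\mathcal T$ is the 3-adic Tate module of the universal elliptic curve. This sheaf comes from a representation of $G$, because $\det\mathcal T=\Z_3(1)$. Let $\overline Y=Y_1\otimes_A\overline\Q$. There are maps
\begin{align*}
H^2(Y_1,\WW(2)\otimes\xi)\otimes\Q&\longrightarrow H^1\bigl(A,H^1(\overline Y,\WW(2)\otimes\xi)\bigr)\otimes\Q\\
&\longrightarrow H^1(A,V\otimes\kappa^{-1})\longrightarrow H^1(R,V\otimes\kappa^{-1}),
\end{align*}
all of them surjective. The first is the edge map of the Leray spectral sequence; it is onto because $\overline Y$ is an affine curve and $H^3(A,\cdot)=0$ for 3-primary coefficients. The second comes from the trace to level one followed by the Hecke projector of $f$, which is a projection onto a direct summand. The third is corestriction in degree~2.

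The composite is invariant under $SL_2(\F_3)$, so the images of the classes $m_1(w)$ already span $H^1(R,V\otimes\kappa^{-1})$. We may take for $w$ the monomials $e_1^{j-1}e_2^{k-1-j}\otimes\zeta_{3^n}^{-1}$ with $1\le j\le k-1$. If in the definition of $m_1(w)$ modulo $3^n$ we omit $\kappa$ and stop the trace at $Y_1\otimes_AR[\mu_{3^n}]$, we obtain in the limit a class $\xx_j\in\HH$. The rest of the trace is $\spc_\kappa$. Thus
\begin{equation}\label{span}
\spc_\kappa(\xx_1),\dots,\spc_\kappa(\xx_{k-1})\ \text{ span }\ H^1(R,V\otimes\kappa^{-1})\quad\text{for every }\kappa.
\end{equation}
This construction of $\xx_j$ is that of \cite[8.4, 8.9, 8.11]{Ka}. Up to a unit of $\Lambda$, the class $\xx_j$ is the $\xi$-part of the system denoted there by $\bigl({}_{c,c}z^{(3)}_{3^nM}(f,1,j,1,S)\bigr)_n$, where $S$ is the set of primes dividing~$3M$.

We now recall three results of Kato. For $1\le r\le k-1$ the space $\mathrm{Fil}^0D_{\rm dR}(V(1-r))$ is a line, and we fix a basis of it. Let $\nu$ be a character of $(\Z/3^n)^\times$. For $x\in\HH$, let $x_{n,r}$ be its image in $H^1(\Q_3(\mu_{3^n}),V(1-r))$, and let $\lambda_{r,\nu}(x)\in\overline\Q_3$ be the coordinate of $\sum_\sigma\bar\nu(\sigma)\,\sigma(\exp^*x_{n,r})$. Here $\exp^*$ is the dual exponential map. The functional $\lambda_{r,\nu}$ factors through $\spc_\kappa$ for $\kappa(y)=y^{r-1}\nu(y)$, and it vanishes on $x$ exactly when $\exp^*\spc_\kappa(x)=0$. We write $L_S$ for $L$-functions with the Euler factors at $S$ removed.

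\begin{itemize}
\item[(K1)] $\HH$ is free of rank one over $\Lambda$ \cite[Theorem 12.4]{Ka}.
\item[(K2)] There is a class $\zz\in\HH$ such that, for all $r$ and $\nu$ as above,
$$\lambda_{r,\nu}(\zz)=C\,L_S(f,\xi\bar\nu,r),$$
with a constant $C\ne0$ depending only on $r$ and $\nu(-1)$ \cite[Theorem 12.5(1)]{Ka}.
\item[(K3)] For $1\le j\le k-1$, with $\xx_j$ normalized as in \cite{Ka},
$$\lambda_{k-1,\nu}(\xx_j)=C'\,\bigl(c^2-c^a\bar\xi\nu(c)\bigr)\bigl(c^2-c^b\bar\xi\nu(c)\bigr)\,L_S(f,\xi\bar\nu,k-1),$$
where the integers $a,b$ and the constant $C'$, which may be zero, depend only on $j$ and $\nu(-1)$ \cite[Theorems 6.6 and 9.7]{Ka}.
\end{itemize}
In (K1) and (K2) we apply Kato's theorems to the newform $f\otimes\bar\xi$, whose representation is $V_f\otimes\xi$. The class $\zz$ is attached to a Betti class with non-zero plus and minus parts. Inverting $M$ does not change the cohomology, since $V$ has no inertia invariants at the primes dividing~$M$.

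\begin{proposition}\label{P3}
For every character $\kappa$ of $\Z_3^\times$, the class $\spc_\kappa(\zz)$ spans the line $H^1(R,V\otimes\kappa^{-1})$ and has non-zero image in $H^1(\Q_3,V\otimes\kappa^{-1})$. In particular $\HH=\Lambda\zz$.
\end{proposition}

\begin{proof}
The ring $\Lambda$ is a product of two principal ideal domains, one for each parity of $\nu$. By (K2) and (K3) there are elements $\rho_j\in\Lambda$ with $\lambda_{k-1,\nu}(\xx_j-\rho_j\zz)=0$ for all $\nu$. None of the functionals $\lambda_{k-1,\nu}$ is zero, because the Euler product in (K2) converges absolutely at $k-1$. So the coordinate of $\xx_j-\rho_j\zz$ in a $\Lambda$-basis of $\HH$ vanishes at infinitely many characters on each component, and hence $\xx_j=\rho_j\zz$. The first assertion now follows from \eqref{span} and Lemma~\ref{L2}. It shows that the coordinate of $\zz$ vanishes at no character, so this coordinate is a unit.
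\end{proof}

The second Iwasawa cohomology group vanishes by Lemma~\ref{L1} and d\'evissage. Proposition~\ref{P3} is therefore Kato's main conjecture for $f\otimes\bar\xi$, up to powers of~3.

\section{Proof of Theorem 1}

In this section $\psi=1$. Write $\chi_D=\chi\nu$ with $\nu\in\{1,\omega\}$, and for $s\in\Z_3$ put
$$\kappa_s(y)=y^{k/2-1}\nu(y)\langle y\rangle^s,\qquad\langle y\rangle=\omega(y)y\in1+3\Z_3.$$
Then $V_D:=V\otimes\kappa_0^{-1}=V_f(k/2)\otimes\chi_D$ satisfies $V_D\cong V_D^*(1)$. Let $\varepsilon=(-1)^{k/2}\operatorname{sgn}D$.

We know that $\spc_{\kappa_0}(\zz)$ is locally non-zero, and we must show that its dual exponential is non-zero when $\varepsilon=1$. For this we use an observation that goes back to Perrin-Riou~\cite{PR1}: when the dual exponential of such a class vanishes, the class is detected by the first derivative of the vector-valued $p$-adic $L$-function.

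Let $\alpha,\beta$ be the roots of $X^2+a_3X+3^{k-1}$, the Hecke polynomial of $f\otimes\chi$ at~3. By \eqref{hat} their 3-adic valuations lie strictly between 0 and $k-1$, so that $V$ is absolutely irreducible locally at~3. They are distinct, because $a_3^2$ is divisible by 16 and $4\cdot3^{k-1}$ is not. They have complex absolute value $3^{(k-1)/2}$, so neither is an integral power of~3.

Thus $f\otimes\chi$ has two 3-adic $L$-functions of non-critical slope. Let $L_\alpha(s)$ and $L_\beta(s)$ be their values at $\kappa_s$; they are analytic in $s$. By \cite[Chapter I, \S\S14, 17, 18]{MTT}, $L_\alpha(0)$ is a non-zero multiple of $L(f,\chi_D,k/2)$, and
\begin{equation}\label{fe}
\langle M\rangle^sL_\alpha(s)=\varepsilon\,\langle M\rangle^{-s}L_\alpha(-s).
\end{equation}
The same holds for $\beta$. (The level $M^2$ of $f\otimes\chi$ is prime to~3, so there is no exceptional zero, and the sign is that of the complex functional equation.)

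\begin{theorem}\label{T3}
Let $D$ be regular and $f\in\BB_k$, with $k$ arbitrary. Then
$$\dim_EH^1_f(\Q,V_D)=\min\bigl(\ord_{s=0}L_\alpha,\ \ord_{s=0}L_\beta\bigr)=\begin{cases}0&\text{if }\varepsilon=1,\\1&\text{if }\varepsilon=-1,\end{cases}$$
where $H^1_f$ denotes the Bloch--Kato Selmer group.
\end{theorem}

\begin{proof}
Let $\HH_{\rm loc}$ be the Iwasawa cohomology of $V$ over $\Q_3(\mu_{3^\infty})$. Since $V$ is locally absolutely irreducible, it has no invariants over this field, and $\HH_{\rm loc}$ is free of rank 2 over $\Lambda$. Let $\mathcal H\supset\Lambda$ be the algebra of $E$-valued locally analytic distributions on $\Z_3^\times$. The representation $V$ is crystalline with Hodge--Tate weights $0$ and $k-1$, and no eigenvalue of Frobenius on $D_{\rm cris}(V)$ is an integral power of~3. In this situation Perrin-Riou's theory~\cite{PR2} provides $\mathcal H$-linear maps
$$\mathcal H\otimes_\Lambda\HH_{\rm loc}\xrightarrow{\ \mathcal L\ }\mathcal H\otimes_ED_{\rm cris}(V)\xrightarrow{\ \Omega\ }\mathcal H\otimes_\Lambda\HH_{\rm loc}$$
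with
\begin{equation}\label{PR}
\Omega\circ\mathcal L=\ell_0\,\ell_1\cdots\ell_{k-2},\qquad\ell_i=\frac{\log[4]}{\log4}-i,
\end{equation}
where $[4]\in\Lambda$ is the group element $4\in\Z_3^\times$; see \cite[Theorem II.13]{Be} and \cite[\S4]{LLZ}. By \cite[Theorem 16.6]{Ka}, the coordinates of $\mathcal L(\zz)(\kappa_s)$ in a basis of Frobenius eigenvectors are non-zero constant multiples of $L_\alpha(s)$ and $L_\beta(s)$.

We have $\ell_i(\kappa_s)=s+k/2-1-i$, so the product in \eqref{PR} has a simple zero at $s=0$. Suppose that $L_\alpha$ and $L_\beta$ both vanished to order at least~2 there. Then so would the coordinates of $\Omega\mathcal L(\zz)$. By \eqref{PR} the coordinates of $\zz$ in a basis of $\HH_{\rm loc}$ would vanish at $\kappa_0$, and $\spc_{\kappa_0}(\zz)$ would be locally zero, contrary to Proposition~\ref{P3}. So the minimum of the two orders is at most~1. By \eqref{fe} both orders are even if $\varepsilon=1$ and odd if $\varepsilon=-1$. This gives the second equality, and it shows that
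\begin{equation}\label{iff}
L(f,\chi_D,k/2)\ne0\quad\Longleftrightarrow\quad\varepsilon=1.
\end{equation}

By Lemma~\ref{L2}(ii) and Proposition~\ref{P3}, the Selmer group consists of the multiples of $\spc_{\kappa_0}(\zz)$ that lie in $H^1_f(\Q_3,V_D)$. Frobenius does not have the eigenvalue 1 on $D_{\rm cris}(V_D)$, and $V_D\cong V_D^*(1)$, so by \cite[\S3]{BK}
\begin{equation}\label{ker}
H^1_f(\Q_3,V_D)=\ker(\exp^*).
\end{equation}
By (K2), the Selmer group is therefore zero if $L_S(f,\chi_D,k/2)\ne0$ and a line otherwise. The omitted Euler factor at 3 does not vanish at $k/2$, so \eqref{iff} completes the proof.
\end{proof}

The non-vanishing in Theorem~\ref{T1} is \eqref{iff}, and the positivity follows because the formula of \cite{KZ} shows that $L(f,\chi_D,k/2)\ge0$.

It remains to count regular discriminants. Among the fundamental discriminants of either sign, the classes $2\bmod3$ and $3\bmod9$ have densities $3/8$ and $1/8$. By the theorem of Davenport and Heilbronn, as refined by Nakagawa and Horie \cite[Theorem 1]{NH}, the 3-torsion subgroup of the class group has mean order~2 as $D$ runs over the negative discriminants in either class. This order is 1 or at least~3, so it is 1 on a subset of relative lower density at least $1/2$. For positive $D$, the map $D\mapsto D^-$ is $D\mapsto-3D$ on the first class and $D\mapsto-D/3$ on the second. It maps each class bijectively onto the negative discriminants of the other, so the same bound holds. In both cases the lower density is at least $\frac12\bigl(\frac38+\frac18\bigr)=\frac14$. \qed

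\section{Numerical examples}

The regular discriminants with $|D|\le60$ are
\begin{gather*}
5,\ 8,\ 12,\ 17,\ 21,\ 41,\ 44,\ 53,\ 56,\ 57,\\
-4,\ -7,\ -15,\ -19,\ -24,\ -40,\ -43,\ -51,\ -52,\ -55.
\end{gather*}
In this range only $29$ and $-31$ satisfy the congruence in \eqref{reg} and fail the class number condition, since $h(-87)=6$ and $h(-31)=3$. Jin proved \eqref{conj} for $D=29$, so that condition is not necessary for \eqref{conj} itself.

\medskip\noindent{\bf $\boldsymbol{d=5}$.} Take $\psi=1$ and $c=7$. Then $L=15$ and $H=\{1,4,7,13\}$, and
$$\frac{15}2\sum_{a\in H}\chi(a)B_2\Bigl(\frac a{15}\Bigr)=\frac45,\qquad\sum_{b\in H}\chi(b)\,[1-\zeta^b]=-2\Bigl[\frac{1+\sqrt5}2\Bigr].$$
Hence $\partial s=\pm20000\,\bigl[\frac{1+\sqrt5}2\bigr]$, in agreement with \eqref{tame}. Because 20000 is prime to~3, we obtain \eqref{conj} for $D=5$ in all weights $k\equiv0\pmod4$ and for $D=-15$ in all weights $k\equiv2\pmod4$.

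\medskip\noindent{\bf $\boldsymbol{d=-4}$.} Again take $\psi=1$ and $c=7$. Now $L=12$ and $H=\{1,7\}$. The two corresponding quantities are $1$ and $-[2+\sqrt3]$, so $\partial s=\pm10000\,[2+\sqrt3]$. This gives \eqref{conj} for $D=-4$ and $D=12$.

\medskip\noindent{\bf Sextic characters.} The prime 67 is inert in $\Q(\sqrt5)$ and in $\Q(i)$, and 3 is a cube modulo~67. So Theorem~\ref{T2} applies to either cubic character $\psi$ modulo~67. For every $f\in\BB_k$ it gives $L(f,\chi_5\psi,k/2)\ne0$ if $4\mid k$, and $L(f,\chi_{-4}\psi,k/2)\ne0$ otherwise. By the Chebotarev theorem, each regular $D$ admits infinitely many such cubic characters.

\section{Proof of Theorem 2}

For non-real characters the functional equation imposes no parity on the order of vanishing. We argue instead by congruence with the quadratic twist, using the fact that a hyperbolic plane has only two isotropic lines. This way of comparing local conditions modulo $\varpi$ is in the spirit of Mazur and Rubin~\cite{MR}; the two lines are studied in general by Burungale, Kobayashi, Nakamura and Ota~\cite{BKNO}.

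Let $\varepsilon=1$, let $M$ and $R$ be attached to $\xi=\chi\psi$, and let $T$ be a stable lattice in $V_D=V_f(k/2)\otimes\chi_D$. Lemma~\ref{L2} applies to $T$ and to $T\otimes\psi$. Since $\psi(3)=1$, the character $\psi$ is trivial on the decomposition group at~3, so both lattices have the same local cohomology
$$P=H^1(\Q_3,T)\cong\OO^2.$$
As $\det T\cong\OO(1)$, local duality gives a perfect symmetric bilinear form on $P$. We consider three direct summands of rank one:
$$P_f=H^1_f(\Q_3,T),\qquad P_1=\operatorname{im}H^1(R,T),\qquad P_\psi=\operatorname{im}H^1(R,T\otimes\psi).$$

The line $P_f$ is its own orthogonal complement \cite[Proposition 3.8]{BK}. The line $P_1$ is isotropic by global reciprocity, since the other local terms vanish by Lemma~\ref{L2}(ii). We have $P_1\ne P_f$, because the Selmer group of $V_D$ is zero by Theorem~\ref{T3}. Since 2 is a unit in $\OO$ and $P$ has an isotropic direct summand, the quadratic form on $P$ is $xy$ in a suitable basis. Its only isotropic lines are the two axes, so $P_1$ and $P_f$ remain distinct modulo~$\varpi$.

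Now $\psi\equiv1\pmod\varpi$. By Lemma~\ref{L2}, both $P_\psi$ and $P_1$ therefore reduce to the image of $H^1(R,\overline T)$ in $H^1(\Q_3,\overline T)$. Hence $P_\psi\ne P_f$, and by \eqref{ker} the map $\exp^*$ is injective on $P_\psi$. By Proposition~\ref{P3}, applied with $\xi=\chi\psi$, the image of $\spc_{\kappa_0}(\zz)$ spans $P_\psi\otimes\Q$. So $\lambda_{k/2,\nu}(\zz)\ne0$, and (K2) gives $L(f,\chi_D\psi,k/2)\ne0$. \qed

\end{document}
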